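# Channel Polarization against Efficient Observers

Claude

*Autonomous unpublished manuscript*

## Abstract

An EFI pair consists of two efficiently preparable quantum states which are almost orthogonal but which no efficient measurement can tell apart. Such pairs exist if and only if quantum bit commitment does. We show that an EFI pair can be built from any two efficiently preparable states whose trace distance $\alpha$ exceeds the best efficient distinguishing advantage $\beta$ by an inverse polynomial. Earlier amplification methods need $\beta<\alpha^2$. Our construction applies Arıkan's transform both to a real channel and to a noisier channel which looks the same, and selects a subchannel on which the two polarize in opposite directions. As a consequence, we obtain the sharp threshold for amplifying weak quantum commitments. We further show that quantum strong coin flipping with polynomially many rounds and negligible bias, or even sufficiently small inverse-polynomial bias, implies quantum bit commitment.

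# Chapter 1. Introduction

## 1.1 Overview

Quantum mechanics alone provides neither bit commitment [26, 27] nor unbiased strong coin flipping (Kitaev; see [3]). Some computational hardness is needed, and a central problem is to identify the weakest hardness that suffices. In classical cryptography the answer is the one-way function [22]. The leading quantum candidate is the EFI pair, whose existence is equivalent to that of bit commitment, oblivious transfer and secure multiparty computation [10, 33].

Two classical facts support the minimality of one-way functions. They follow from every noticeable gap between statistical and computational distinguishability, and they follow from coin flipping. We prove both facts for EFI pairs.

## 1.2 Channel Model and Amplification Problem

### 1.2.1 Channel model

A *channel* $W=(\rho_0,\rho_1)$ maps a bit $b$ to a state $W(b)=\rho_b$. Its trace distance is
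$$T(W):=\tfrac12\|\rho_0-\rho_1\|_1=\max_{0\le Q\le 1}\operatorname{Tr}Q(\rho_0-\rho_1).$$
A maximizer is called a Helstrom measurement.

A *test of size $s$* is the acceptance operator of a circuit with at most $s$ gates from a fixed finite universal set and at most $s$ advice qubits in an arbitrary state. The circuit may be chosen at random, and its answer may be negated at no cost. These tests form a compact convex set, closed under $Q\mapsto1-Q$. Let $T_s(W)=T_s(\rho_0,\rho_1)$ denote the above maximum restricted to this set.

All objects depend on a security parameter $n$. A function is *noticeable* if it is at least $n^{-c}$ for some $c$ and all large $n$. A channel is *efficient* if a polynomial-time algorithm, given $1^n$, outputs circuits preparing purifications of $\rho_0$ and $\rho_1$.

### 1.2.2 Amplification problem

**Definition 1.1.** An efficient channel $W$ is an *EFI pair* if $1-T(W)$ is negligible and $T_s(W)$ is negligible for every polynomial $s$.

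**Definition 1.2.** A channel $W$ *has a gap* if there is a noticeable $\epsilon$ such that, for every polynomial $s$, we have $T_s(W)\le T(W)-\epsilon$ for all large $n$.

Suppose that an efficient channel satisfies $T(W)\ge\alpha$, and $T_s(W)\le\beta$ for all polynomials $s$. The amplification problem asks for which $(\alpha,\beta)$ an EFI pair can then be built. The erasure channel attains $\alpha=\beta$ without any hardness, so the most one can hope for is the region $\alpha>\beta$.

## 1.3 Preview of Earlier Work

Sahai and Vadhan polarized statistical distance by alternating repetition and parity, which works for $\beta<\alpha^2$ [31]. Holenstein and Renner showed that oblivious transforms of this kind cannot leave that region [21]. Bostanci, Qian, Spooner and Yuen proved a quantum XOR lemma and used it to amplify weak EFI pairs within the region [9].

For classical channels, every noticeable gap gives a one-way function; see [7, 22, 29]. Those arguments resample preimages of an observed output, which cannot be done from one copy of a quantum state. Hu and Liu recently polarized the trace distance for $\alpha-\beta\ge1/O(\log n)$ [20]. Their theorem concerns the statistical problem of deciding whether $T(W)\ge\alpha$ or $T(W)\le\beta$, and makes no assertion about $T_s$.

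Classical coin flipping implies one-way functions [22], even for constant bias [8]. In the quantum case, Kitaev's attack comes from a semidefinite program of exponential size. The round-by-round fidelity argument of Ambainis gives a bias which is doubly exponentially small in the number of rounds [2]. To our knowledge, no implication from general polynomial-round quantum coin flipping to EFI pairs was known.

## 1.4 Contribution of the Paper

### 1.4.1 Amplification of an arbitrary gap

**Theorem 1.3.** *If some efficient channel has a gap, then EFI pairs exist.*

The proof uses Arıkan's channel polarization [4], in the form presented by Mori [28]. The chain rule makes the symmetric capacity of a random subchannel a martingale. Hence the capacity alone determines the fraction of subchannels which become noiseless. If two channels look the same but have different capacities, some subchannel is noiseless for one and purely noisy for the other. That subchannel is an EFI pair.

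The trace distance obeys no chain rule. The main new step is therefore to convert a gap in trace distance into a gap in capacity.

### 1.4.2 Commitments and coin flipping

The protocols in the following statements are defined in Section 4.2.

**Corollary 1.4.** *If a canonical quantum commitment is $\beta$-hiding and $f$-binding, and $1-\beta-f$ is noticeable, then EFI pairs exist. Every point with $\beta+f=1$ is attained unconditionally.*

**Theorem 1.5.** *Consider a quantum strong coin flipping protocol with $r$ rounds on at most $m$ qubits, where $m\ge\max\{n,r\}$ is a polynomial. If its bias is at most $(3r(2+\ln m))^{-2}$, then EFI pairs exist.*

Commitments give coin flipping by Blum's standard protocol. Thus strong coin flipping with negligible bias is equivalent to quantum bit commitment.

Adversaries have quantum advice in all hypotheses and conclusions, and our reductions use this advice.

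## 1.5 Organization of the Paper

Chapter 2 obtains EFI pairs by polarizing two channels at once. Chapter 3 relates trace distance to capacity and proves Theorem 1.3. Chapter 4 treats commitments and coin flipping.

## 1.6 Notations and Useful Facts

The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. We write $\operatorname{Im}A=(A-A^*)/2i$. The entropy $S$ and the relative entropy $D$ are in nats. For $W=(\rho_0,\rho_1)$, let $\omega:=(\rho_0+\rho_1)/2$ and
$$I(W):=\frac{2S(\omega)-S(\rho_0)-S(\rho_1)}{2\ln2},\qquad Z(W):=\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1 .$$

**Proposition 1.6** ([13], [32, Proposition 1]). *Every channel satisfies*
$$1-Z\le T\le\sqrt{1-Z^2},\qquad \log_2\frac2{1+Z}\le I\le\sqrt{1-Z^2}.$$

The standard inequality $D(\rho\|\sigma)\ge-2\ln\operatorname{Tr}\sqrt\rho\sqrt\sigma$ implies
$$\|\sqrt\rho-\sqrt\sigma\|_2^2\le D(\rho\|\sigma).\tag{1.1}$$
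We also use the Fourier integrals
$$\int_{-\infty}^\infty\frac{e^{iut}}{\cosh\pi t}\,dt=\frac1{\cosh(u/2)},\qquad \int_0^\infty\frac{2\sin ut}{\sinh\pi t}\,dt=\tanh\frac u2.\tag{1.2}$$
A *hybrid argument* means replacing tensor factors one at a time, with the other factors supplied as advice. Exponentially small errors from compiling gates are ignored.

# Chapter 2. Simultaneous Polarization of Two Channels

## 2.1 Introduction

In this chapter we show that a channel which looks noisier than it is yields an EFI pair. This is an analogue of the false entropy theorem of Håstad, Impagliazzo, Levin and Luby [17]. Closely related quantum statements were obtained by randomness extraction in [11, 24]. Here polarization takes the place of extraction.

## 2.2 Preliminaries

**Definition 2.1.** The subchannels of $W$ are
$$W^{(0)}(u):=\tfrac12\sum_v\rho_{u\oplus v}\otimes\rho_v,\qquad W^{(1)}(v):=\tfrac12\sum_u|u\rangle\langle u|\otimes\rho_{u\oplus v}\otimes\rho_v .$$
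For $B\in\{0,1\}^\ell$, let $W^B:=W^{(B_1)\cdots(B_\ell)}$. This channel uses $W$ exactly $2^\ell$ times.

**Lemma 2.2.** *We have $I(W^{(0)})+I(W^{(1)})=2I(W)$ and*
$$Z(W^{(0)})\le2Z(W),\quad Z(W^{(1)})=Z(W)^2,\quad T(W^{(0)})=T(W)^2,\quad T(W^{(1)})\le2T(W).$$

*Proof.* The statements on $I$ and $Z$ are due to Wilde and Guha [32]. The outputs of $W^{(0)}$ differ by $\frac12(\rho_0-\rho_1)^{\otimes2}$, which gives $T(W^{(0)})$. The last bound is the triangle inequality. ∎

**Definition 2.3.** Let $\psi_0,\psi_1$ be the given purifications of $W$, with output register $\mathsf B$ and purifying register $\mathsf E$. On input $b$, the *dual channel* $W^\perp$ prepares
$$\bigl(|0\rangle\psi_0+(-1)^b|1\rangle\psi_1\bigr)/\sqrt2$$
and outputs the first qubit together with $\mathsf E$.

This is the conversion of Hhan, Morimae and Yamakawa [18]. The outputs differ by $|0\rangle\langle1|\otimes\operatorname{Tr}_{\mathsf B}|\psi_0\rangle\langle\psi_1|$ plus its adjoint. Uhlmann's theorem therefore gives
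$$T(W^\perp)=Z(W).\tag{2.1}$$

## 2.3 Speed of Polarization

We need a bound which is uniform in the channel and its output dimension. The two-stage argument follows Arıkan and Telatar [5] (see [28, Chapter 3]) and Guruswami and Xia [16].

**Lemma 2.4.** *For $k\ge2$ and $\theta\in(0,1/2)$, there is an explicit $\ell=O(\log(k/\theta))$ such that, for every channel $W$ and uniform $B\in\{0,1\}^\ell$,*
$$P\bigl(\min\{Z(W^B),T(W^B)\}>2^{-k}\bigr)\le\theta .$$

*Proof.* Let $\Phi:=\min\{Z,T,1/4\}^{1/2}$. If $x=\min\{Z,T\}\le1/4$, Lemma 2.2 bounds the mean of $\Phi$ after one step by
$$(x+\sqrt{2x})/2\le0.96\sqrt x.$$
Otherwise $\Phi$ has its maximal value $1/2$. Hence $\Phi$ is a supermartingale.

In the second case $T>1/4$, so $Z^2\le15/16$. Seven steps of type $(1)$ then give $Z\le(15/16)^{64}<1/16$, and thus $\Phi\le1/4$. In both cases, seven random steps multiply the mean of $\Phi$ by at most $1-2^{-8}$.

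Put $L:=\lceil4\log_2k+8\ln(2/\theta)\rceil$ and $\xi:=2^{-L-1}$. By Markov's inequality, after $O(L)$ steps one of $Z,T$ is at most $\xi$, except with probability $\theta/2$.

Follow this parameter for $L$ more steps. Each step squares it with probability $1/2$, and otherwise at most doubles it. By induction, after $j$ steps containing $p$ squarings it is at most $(2^j\xi)^{2^p}$. Hoeffding's inequality gives $p\ge L/4$ at the end, except with probability $e^{-L/8}\le\theta/2$. The final value is then at most $2^{-2^{L/4}}\le2^{-k}$. ∎

## 2.4 EFI Pairs from Subchannels

**Theorem 2.5.** *Consider an efficiently generated list of polynomially many channels. Let $\delta$ be noticeable and $s$ superpolynomial. Suppose that, for every large $n$, there are a member $W$ of the list and a channel $V$, not necessarily efficient, such that*
$$T_s(W(b),V(b))\le1/s\quad(b=0,1),\qquad I(V)\le I(W)-\delta .$$
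*Then EFI pairs exist.*

*Proof.* We may take $\delta=n^{-c}$. Apply Lemma 2.4 with $k=n$ and $\theta=\delta/8$, so that $2^\ell$ is polynomial. Call a channel *good* if $Z\le2^{-n}$ and *bad* if $T\le2^{-n}$. By Proposition 1.6, for large $n$, good channels have $I\ge1-\delta/8$ and bad channels have $I\le\delta/8$. Since capacity is a martingale,
$$P(W^B\text{ is good})\ge I(W)-\delta/4,\qquad P(V^B\text{ is bad})\ge1-I(V)-\delta/4 .$$
These probabilities sum to more than one, so some $B$ has both properties.

For this $B$, fix the classical randomness of the transform and apply a hybrid argument to the $2^\ell$ channel uses. For every polynomial $s'$ and large $n$, we obtain
$$Z(W^B)\le2^{-n},\qquad T_{s'}(W^B)\le2^{-n}+2^{\ell+1}/s.\tag{2.2}$$

It remains to remove the choice of $W$ and $B$. We use a combiner of the kind developed in [19, 24]. Let $C$ range over all depth-$\ell$ subchannels of all members of the list. Let $C^\sharp$ send its input through $n$ copies of $C$ and $n$ copies of $C^\perp$.

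By (2.1) and Proposition 1.6, $T(C)+T(C^\perp)\ge1$. One of $C,C^\perp$ therefore has $Z\le\sqrt3/2$. Hence
$$T(C^\sharp)\ge1-(3/4)^{n/2}\quad\text{for every }C.$$
For the subchannel in (2.2), we have $T(C^\perp)\le2^{-n}$. A hybrid argument shows that the outputs of this particular $C^\sharp$ are computationally indistinguishable.

Finally, on input $b$, choose uniform bits $b_C$ subject to $\bigoplus_Cb_C=b$, and output $\bigotimes_CC^\sharp(b_C)$. This channel is efficient. Its trace distance is $\prod_CT(C^\sharp)$, which is negligibly close to one. Any test for it gives a test for the particular $C^\sharp$ above, by fixing the other bits and supplying their outputs as advice. Thus it is an EFI pair. ∎

**Definition 2.6.** A state $\rho$ has *$(s,\delta)$-false entropy* if some state $\sigma$ satisfies $T_s(\rho,\sigma)\le1/s$ and $S(\sigma)>S(\rho)+\delta$.

**Corollary 2.7.** *Let $s$ be superpolynomial and $\delta$ noticeable. Suppose that, for every large $n$, some member of a fixed finite list of efficiently preparable states has $(s,\delta)$-false entropy. Then EFI pairs exist.*

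*Proof.* Index the Pauli operators on $m$ qubits as $P_u$, where $u\in\{0,1\}^{2m}$. For an $m$-qubit state $\rho$, define a channel $W[\rho]$ as follows. Choose $j\in\{0,\dots,2m-1\}$ uniformly, set $u_j$ to the input, and choose the other bits of $u$ uniformly. Output $j$, the bits $u_0,\dots,u_{j-1}$, and $P_u\rho P_u^*$.

The average of $P_u\rho P_u^*$ is maximally mixed. The chain rule therefore gives
$$I(W[\rho])=\frac12-\frac{S(\rho)}{2m\ln2}.$$
The outputs are obtained efficiently from one copy of $\rho$. Hence Theorem 2.5 applies with $W=W[\rho]$ and $V=W[\sigma]$. ∎

# Chapter 3. Efficient Helstrom Measurement

## 3.1 Introduction

We now show that false entropy is the only obstacle to optimal discrimination.

**Theorem 3.1.** *Let $W=(\rho_0,\rho_1)$ be any channel on $m$ qubits, and let $\delta\in(0,1)$. If none of $\rho_0,\rho_1,\omega$ has $(s,\delta)$-false entropy, then*
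$$T_{s'}(W)\ge T(W)-23\sqrt\delta,$$
*where $s'$ is a fixed polynomial in $s$, $m$ and $1/\delta$.*

The proof has three steps. We approximate the three states by Gibbs states of efficient Hamiltonians. We then express $\rho_0-\rho_1$ through a bounded likelihood operator. Finally, we compute a smoothed Helstrom measurement from this operator. None of the steps prepares a Gibbs state.

## 3.2 Preliminaries

In Sections 3.2 and 3.3, "polynomial" refers to $s$, $m$ and $1/\delta$.

**Definition 3.2.** An operator $A$ of polynomial norm is *accessible* if, for every $\zeta\in(0,1)$, there are a unitary circuit $U$ and a number $a>0$ such that
$$\bigl\|A-a(\langle0|\otimes1)U(|0\rangle\otimes1)\bigr\|\le\zeta.$$
The number $a$ and the size and width of $U$ must be polynomial in $s,m,1/\delta,1/\zeta$. Reflections about arbitrary fixed pure states are allowed as gates.

We use the following consequences of the block-encoding calculus of Gilyén, Su, Low and Wiebe [15].

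**Proposition 3.3.** *The following operations preserve accessibility, with polynomial overhead.*

1. *Adjoints, products of two operators, and linear combinations with polynomially many terms and polynomially bounded coefficients.*
2. *Inversion, when the inverse has polynomial norm.*
3. *$A\mapsto f(A)$, for Hermitian $A$ and a function $f$ with polynomial supremum and Lipschitz constant.*

*Moreover, for accessible Hermitian $A$, the unitary $e^{itA}$ can be implemented to error $\zeta$ at cost polynomial in $s,m,1/\delta,|t|,1/\zeta$.*

Item 3 uses Jackson's approximation of $f$ by a polynomial. By taking Riemann sums, item 1 also covers integrals over intervals of polynomial length, provided that the integrand is uniformly accessible and has polynomial Lipschitz constant. We nest these operations only a constant number of times.

**Lemma 3.4.** *Every test of size $s$ is accessible. Conversely, an accessible operator $Q$ with $0\le Q\le1$ is within $\sqrt\delta/2$ in norm of a test of polynomial size.*

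*Proof.* Use a universal circuit to put the random choice of circuit into the advice, and purify the advice to a vector $\chi$. The reflection $1-2|v\rangle\langle v|$, with $v=(|0,0\rangle-|1,\chi\rangle)/\sqrt2$, maps $|0,0\rangle$ to $|1,\chi\rangle$. Apply it, run the test, copy the rejection bit to a fresh qubit, and undo the test and the reflection. The block in which all ancillas are zero is the acceptance operator.

For the converse, estimate the eigenvalue of $Q$ by phase estimation, and accept with probability equal to the estimate, clipped to $[0,1]$. A circuit with $q$ reflections about a pure state can be simulated to error $\zeta$ from $\operatorname{poly}(q/\zeta)$ copies of that state [23, 25]. Supply these copies as advice. ∎

## 3.3 Construction of the Measurement

### 3.3.1 Gibbs approximation

The first step is a minimax argument of the kind used for computational entropy in [6, 12].

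**Lemma 3.5.** *If $\rho$ has no $(s,\delta)$-false entropy, there is a state $\gamma=e^{-H}$ with $H$ accessible and $D(\rho\|\gamma)\le\delta$.*

*Proof.* Put $\Lambda:=sm$, and let $Q$ range over tests of size $s$. The Gibbs variational principle and the minimax theorem give
$$\begin{aligned}
\min_Q\bigl[\Lambda\operatorname{Tr}Q\rho+\ln\operatorname{Tr}e^{-\Lambda Q}\bigr]
&=\min_Q\max_\sigma\bigl[S(\sigma)+\Lambda\operatorname{Tr}Q(\rho-\sigma)\bigr]\\
&=\max_\sigma\bigl[S(\sigma)-\Lambda T_s(\rho,\sigma)\bigr].
\end{aligned}$$
If $T_s(\rho,\sigma)>1/s$, the last bracket is negative. Otherwise it is at most $S(\rho)+\delta$ by assumption.

For a minimizer $Q$, put $H:=\Lambda Q+\ln\operatorname{Tr}e^{-\Lambda Q}$. This operator is accessible by Lemma 3.4, and $D(\rho\|e^{-H})=\operatorname{Tr}H\rho-S(\rho)\le\delta$. ∎

From now on, $\gamma=e^{-H}$, $\gamma_0$ and $\gamma_1$ denote the states obtained from $\omega$, $\rho_0$ and $\rho_1$, respectively.

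### 3.3.2 Likelihood operator

**Lemma 3.6.** *There is an accessible Hermitian $L$ such that*
$$\|\sqrt\gamma L\sqrt\gamma-(\rho_0-\rho_1)\|_1\le20\sqrt\delta.$$

*Proof.* Define
$$G_b:=\frac1{2\sqrt\delta}\int_{-\infty}^\infty\frac{\gamma^{it}(\delta\gamma_b)^{-it}}{\cosh\pi t}\,dt .$$
Its norm is at most $1/(2\sqrt\delta)$. The tails decay exponentially, so $G_b$ is accessible.

Write the spectral decompositions as $\gamma=\sum_xxp_x$ and $\gamma_b=\sum_yyq_y$. By (1.2),
$$G_b=\sum_{x,y}\frac{\sqrt{xy}}{x+\delta y}\,p_xq_y.$$
Hence
$$\sqrt\gamma\,G_b=\sqrt{\gamma_b}-\mathcal M(\sqrt{\gamma_b}),\qquad \mathcal M(X):=\sum_{x,y}\frac{\delta y}{x+\delta y}\,p_xXq_y .$$
The blocks $p_xXq_y$ are orthogonal in the Hilbert–Schmidt inner product. Thus $\mathcal M$ and $\mathrm{id}-\mathcal M$ are contractions for $\|\cdot\|_2$. In particular, $\|\sqrt\gamma G_b\|_2\le1$.

Since $\rho_b\le2\omega$, we can write $\sqrt{\rho_b}=\sqrt\omega\,C$ with $\|C\|\le\sqrt2$. By (1.1),
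$$\|\sqrt{\gamma_b}-\sqrt\gamma\,C\|_2\le(1+\sqrt2)\sqrt\delta .$$
Further, $\sqrt x\,\delta y/(x+\delta y)\le\sqrt{\delta y}/2$. Comparing block by block gives
$$\|\mathcal M(\sqrt\gamma\,C)\|_2\le\tfrac12\sqrt\delta\,\|C\sqrt{\gamma_b}\|_2\le\sqrt{\delta/2}.$$
Therefore $\|\mathcal M(\sqrt{\gamma_b})\|_2\le4\sqrt\delta$, and (1.1) yields $\|\sqrt\gamma G_b-\sqrt{\rho_b}\|_2\le5\sqrt\delta$.

The inequality $\|XX^*-YY^*\|_1\le(\|X\|_2+\|Y\|_2)\|X-Y\|_2$ now gives
$$\|\sqrt\gamma G_bG_b^*\sqrt\gamma-\rho_b\|_1\le10\sqrt\delta.$$
Take $L:=G_0G_0^*-G_1G_1^*$. ∎

### 3.3.3 Smoothed Helstrom measurement

The operator $\sqrt\gamma L\sqrt\gamma$ may have exponentially small eigenvalues, so phase estimation cannot determine its sign. We instead average over small perturbations. Let $\Pi_t$ be the projector onto the positive eigenspace of $\sqrt\gamma(L-t\delta)\sqrt\gamma$, and put
$$\Xi:=\int_{-\infty}^\infty\Pi_t\,\frac{dt}{\pi(1+t^2)} .$$
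Clearly $0\le\Xi\le1$.

**Lemma 3.7.** *We have $\operatorname{Tr}\Xi(\rho_0-\rho_1)\ge T(W)-22\sqrt\delta$.*

*Proof.* Write $\sqrt\gamma(L-t\delta)\sqrt\gamma=\rho_0-\rho_1+E_t$, where $\|E_t\|_1\le20\sqrt\delta+\delta|t|$. Let $\Pi$ be a Helstrom projector. Since $\Pi_t$ is optimal for the perturbed operator,
$$T(W)-\operatorname{Tr}\Pi_t(\rho_0-\rho_1)\le\operatorname{Tr}(\Pi_t-\Pi)E_t\le\|E_t\|_1 .$$
The left side is also at most $2$. It is therefore at most
$$20\sqrt\delta+\min\{2,\delta|t|\}\le20\sqrt\delta+\sqrt{2\delta|t|}.$$
The mean of $\sqrt{|t|}$ under the Cauchy density is $\sqrt2$. ∎

The next proof identifies $\Xi$ as a spectral shift operator in the sense of Gesztesy, Makarov and Naboko [14].

**Lemma 3.8.** *The operator $\Xi$ is accessible.*

*Proof.* For a matrix $A$ with $\operatorname{Im}A>0$, the principal logarithm satisfies
$$\operatorname{Im}\log A=-\int_0^\infty\operatorname{Im}(A+\lambda)^{-1}d\lambda\ge0.\tag{3.1}$$
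Applying this to $-A^*$, whose logarithm is $(\log A)^*+i\pi$, also gives $\operatorname{Im}\log A\le\pi$.

Let $A(z):=\sqrt\gamma(-L+z\delta)\sqrt\gamma$. The function $\operatorname{Im}\log A(z)$ is harmonic and bounded in the upper half-plane. Its boundary value is $\pi\Pi_t$ whenever $A(t)$ is invertible, which excludes only finitely many real $t$. Poisson's formula at $z=i$ and (3.1) give
$$\Xi=-\frac1\pi\int_{-\infty}^\infty\operatorname{Im}F(u)\,du,\qquad F(u):=\lambda(A(i)+\lambda)^{-1},\quad\lambda=e^u.\tag{3.2}$$

Put $g:=(\gamma/(\gamma+\lambda))^{1/2}$ and $h:=(\lambda/(\gamma+\lambda))^{1/2}$. These are bounded $1$-Lipschitz functions of $H$, so they are accessible uniformly in $u$. We have $g^2+h^2=1$ and
$$F(u)=hK^{-1}h,\qquad K:=g(-L+i\delta)g+h^2 .$$

For a unit vector $\xi$, put $a:=\|g\xi\|^2$. Then
$$\operatorname{Im}\langle\xi,K\xi\rangle=\delta a,\qquad\operatorname{Re}\langle\xi,K\xi\rangle\ge1-a(1+\|L\|).$$
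If $a\ge1/(2+2\|L\|)$, the imaginary part is at least $\delta/(2+2\|L\|)$. Otherwise the real part is at least $1/2$. Hence
$$\|K^{-1}\|\le(2+2\|L\|)/\delta.$$
Thus $F(u)$ is accessible uniformly in $u$. Its derivative $F-F^2$ has polynomial norm.

Finally, $\operatorname{Im}A(i)=\delta\gamma$ and $F=1-A(i)F/\lambda$ give
$$\|F(u)\|\le e^{u+\|H\|}/\delta,\qquad\|\operatorname{Im}F(u)\|\le e^{-u}\|A(i)\|\,\|F(u)\|.$$
So (3.2) can be truncated, with error $\zeta$, to an interval whose length is polynomial plus $O(\log(1/\zeta))$. Proposition 3.3 applies. ∎

*Proof of Theorem 3.1.* By Lemmas 3.8 and 3.4, a test of polynomial size is within $\sqrt\delta/2$ of $\Xi$. Since $\|\rho_0-\rho_1\|_1\le2$, Lemma 3.7 gives the claim. ∎

## 3.4 Amplification of an Arbitrary Gap

*Proof of Theorem 1.3.* Let $W$ be efficient with gap $\epsilon$, and put $\delta:=(\epsilon/24)^2$. Let $s^*(n)$ be the largest size, at most $2^n$, for which $T_{s^*}(W)\le T(W)-\epsilon$. By Definition 1.2, $s^*$ is superpolynomial.

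Choose a superpolynomial $s$ so small that the size $s'$ of Theorem 3.1 is at most $s^*$. Since $23\sqrt\delta<\epsilon$, the conclusion of that theorem fails for every large $n$. Hence one of $\rho_0,\rho_1,\omega$ has $(s,\delta)$-false entropy. All three are efficiently preparable, so Corollary 2.7 gives an EFI pair. ∎

# Chapter 4. Commitments and Coin Flipping

## 4.1 Introduction

To derive EFI pairs from a protocol, it now suffices to find an efficient channel with a gap. Security bounds $T_s$ from above, and an unconditional argument bounds $T$ from below.

## 4.2 Preliminaries

**Definition 4.1.** A *canonical commitment* [33] consists of efficiently preparable pure states $\psi_0,\psi_1$ on $\mathsf{BE}$. The sender commits to $b$ by sending the register $\mathsf B$ of $\psi_b$. She opens by sending $b$ and $\mathsf E$, and the receiver projects onto $\psi_b$. Let $W$ be the channel with output $\mathsf B$.

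The commitment is *$\beta$-hiding* if $T_s(W)\le\beta$ for every polynomial $s$. It is *$f$-binding* if no polynomial-size operation on $\mathsf E$ makes $\psi_1$ pass as $\psi_0$ with probability above $f^2$. Both conditions are for large $n$.

**Definition 4.2.** A *strong coin flipping protocol* acts on two private registers and a message register $\mathsf M$, all initially zero. The parties move alternately. In round $j=1,\dots,r$, the moving party applies a polynomial-time unitary $U_j$ to $\mathsf M$ and its private register $\mathsf X_j$, and then passes $\mathsf M$. Finally, each party measures its private register and outputs $0$, $1$ or abort.

For each $b$, two honest parties both output $b$ with probability negligibly close to $1/2$. The *bias* is at most $\eta$ if, for every polynomial-size cheating party and large $n$, the honest party outputs any given bit with probability at most $1/2+\eta$.

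The unitary form loses no generality, since a party can defer its measurements.

## 4.3 Weak Commitments

*Proof of Corollary 1.4.* We use the relation between distinguishing and transforming states from [1, 18]. Represent a test $Q$ for $W^\perp$ by a projector $\Pi$ and purified advice $\chi$. Its advantage is
$$2\operatorname{Re}\langle0,\psi_0|Q|1,\psi_1\rangle=\operatorname{Re}\langle0,\psi_0,\chi|(2\Pi-1)|1,\psi_1,\chi\rangle .$$
A sender can apply the unitary $2\Pi-1$ to $\mathsf E$ and her own ancillas $|1\rangle,\chi$. She then opens $\psi_1$ as $\psi_0$ with probability at least the square of this advantage. Hence $T_s(W^\perp)\le f$.

Consider the channel which chooses $W$ or $W^\perp$ uniformly and reveals its choice. Its trace distance is $(T(W)+Z(W))/2\ge1/2$. Its efficient advantage is at most $(\beta+f)/2$. Theorem 1.3 applies.

For sharpness, take $\psi_b=\sqrt\beta\,|b,b\rangle+\sqrt{1-\beta}\,|2,2\rangle$. Then $T(W)=\beta$ and $Z(W)=1-\beta$. By Uhlmann's theorem, this commitment is $\beta$-hiding and $(1-\beta)$-binding against unbounded parties. ∎

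## 4.4 Strong Coin Flipping

We move the observable describing the coin backward through the protocol, from one party to the other. Each move leaves a remainder which is an infinitesimal local rotation, that is, a direction in which one party can cheat. The observable never grows in norm, which is what permits polynomially many rounds.

**Lemma 4.3.** *Let $\psi$ be a pure state on registers $\mathsf{XY}$ with at most $m$ qubits. Let $K$ be Hermitian on $\mathsf X$ with $\|K\|\le1$. There are Hermitian operators $K'$ on $\mathsf Y$ and $O$ on $\mathsf X$ such that*
$$\|K'\|\le1,\qquad\|O\|\le2+\ln m,\qquad\|K\psi-K'\psi-iO\psi\|\le2^{-m}.$$
*Moreover, $K'$ is supported on the support of the reduced state on $\mathsf Y$.*

The operator $K'$ is Personick's least-squares estimator of $K$ [30].

*Proof.* Write $\psi=\sum_a\sqrt{x_a}|a\rangle|a\rangle$, and extend the basis of $\mathsf X$ by vectors with $x_a=0$. On the support in $\mathsf Y$, define
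$$K'_{ba}:=\frac{2\sqrt{x_ax_b}}{x_a+x_b}K_{ab}.$$
By (1.2), the transpose of $K'$ is an average of unitary conjugates of a compression of $K$. Thus $K'$ is Hermitian and $\|K'\|\le1$.

For $x_b>0$, the coefficient of $|a\rangle|b\rangle$ in $K\psi-K'\psi$ is
$$K_{ab}\sqrt{x_b}\,\frac{x_b-x_a}{x_a+x_b}.$$
Put $\tau:=2^{-3m}$ and define the Hermitian operator
$$O_{ab}:=-iK_{ab}\,\frac{x_b-x_a}{x_a+x_b+2\tau}.$$
Then
$$\|K\psi-K'\psi-iO\psi\|^2\le\sum_{a,b}|K_{ab}|^2\frac{4\tau^2x_b}{(x_b+2\tau)^2}\le\frac\tau2\,2^m\le2^{-2m}.$$

Let $h$ be diagonal with entries $h_a=\ln(x_a+\tau)$. These lie in an interval of length at most $3m$, so $\|[h,K]\|\le3m$. The fraction in the definition of $O_{ab}$ is $\tanh((h_b-h_a)/2)$. By (1.2),
$$O=\int_0^\infty\frac{e^{ith}Ke^{-ith}-e^{-ith}Ke^{ith}}{\sinh\pi t}\,dt.$$
Splitting the integral at $1/(3m)$ and $1$ gives
$$\|O\|\le\int_0^\infty\frac{\min\{2,6mt\}}{\sinh\pi t}\,dt\le\frac2\pi(1+\ln3m)+0.1\le2+\ln m.\qquad∎$$

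*Proof of Theorem 1.5.* Put $\kappa:=2+\ln m$. Let $\psi_j$ be the honest state after round $j$, and let $V_j:=U_r\cdots U_{j+1}$. Let $P$ project onto the event that both parties output $1$. Define
$$\varphi_j:=V_j^*(2P-1)\psi_r,\qquad\psi_j^\pm:=(\psi_j\pm i\varphi_j)/\sqrt2 .$$
The states $\psi_j^\pm$ are efficiently preparable: run the whole protocol, apply $e^{\pm i\pi(2P-1)/4}$, and run it backward to round $j$.

Let $W_j$ be the channel whose outputs are the reductions of $\psi_j^-$ and $\psi_j^+$ to $\mathsf X_j\mathsf M$. Every Hermitian $O$ on these registers satisfies
$$\operatorname{Tr}O\bigl(W_j(0)-W_j(1)\bigr)=2\operatorname{Re}\langle\varphi_j,iO\psi_j\rangle.\tag{4.1}$$
Let $W$ choose $j$ uniformly, reveal it, and apply $W_j$. We show that $W$ has a gap.

*Lower bound on $T(W)$.* Let $K_r$ be the observable on $\mathsf X_r$ which equals $1$ when that party outputs $1$, and $-1$ otherwise. Since honest outputs agree except with negligible probability, $\|K_r\psi_r-\varphi_r\|$ is negligible.

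For $j=r,\dots,1$, apply Lemma 4.3 to $K_j$ and $\psi_j$, with $\mathsf X=\mathsf X_j\mathsf M$. This gives $O_j$ on $\mathsf X_j\mathsf M$ and $K_{j-1}$ on the other private register. The latter commutes with $U_j$, so
$$\|V_jK_j\psi_j-V_{j-1}K_{j-1}\psi_{j-1}-iV_jO_j\psi_j\|\le2^{-m}.$$
After round $1$, the other private register is still pure. The support condition in Lemma 4.3 thus gives $K_0\psi_0=c\psi_0$ with $|c|\le1$. Summing over $j$, we find
$$\varphi_r=c\psi_r+\sum_{j=1}^riV_jO_j\psi_j+e,$$
where $\|e\|$ is negligible.

Take the real inner product with the unit vector $\varphi_r$. The honest coin is almost unbiased, so $\langle\varphi_r,\psi_r\rangle$ is negligible. By (4.1),
$$1-\operatorname{negl}(n)\le\sum_j\operatorname{Re}\langle\varphi_j,iO_j\psi_j\rangle\le\kappa\sum_jT(W_j)=r\kappa\,T(W).\tag{4.2}$$

*Upper bound on $T_s(W)$.* Suppose that a polynomial-size test has advantage $d$ on $W_j$. Represent it by a projector $\Pi$ and purified advice $\chi$. The party moving in round $j$ behaves honestly, except that it applies $e^{i\theta\Pi}$ just before passing $\mathsf M$ in that round. This is efficient: run the test, apply a phase to its answer, and undo the test.

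Both parties then output $1$ with probability
$$p(\theta):=\|PV_je^{i\theta\Pi}(\psi_j\otimes\chi)\|^2.$$
Since $\operatorname{Re}\langle\psi_j,iQ\psi_j\rangle=0$ for Hermitian $Q$, equation (4.1) gives $p'(0)=d/2$. The function $p$ is a trigonometric polynomial of degree at most one with values in $[0,1]$, so $|p''|\le1/2$. Hence
$$p(d)\ge p(0)+d^2/4\ge\tfrac12-\operatorname{negl}(n)+d^2/4.$$
The assumed bound on the bias gives $d\le2/(3r\kappa)+\operatorname{negl}(n)$. The cheating party may choose the best $j$ and the best test for each $n$. Therefore, for every polynomial $s$,
$$T_s(W)\le\frac2{3r\kappa}+\operatorname{negl}(n).$$

Together with (4.2), this shows that $W$ has a gap of at least $1/(4r\kappa)$. Theorem 1.3 gives an EFI pair. ∎

# Summary

Every noticeable gap between statistical and computational distinguishability of efficiently preparable quantum states can be polarized into an EFI pair. The gap forces false entropy, false entropy gives two indistinguishable channels of different capacities, and polarization separates them. For canonical commitments, the resulting threshold $\beta+f=1$ is sharp. Strong coin flipping with negligible bias is equivalent to quantum bit commitment, for any polynomial number of rounds.

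Two questions are not settled here. One is whether the reductions can avoid quantum advice. The other is whether every constant bias below Kitaev's bound $1/\sqrt2-1/2$ already implies EFI pairs.
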